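# A Holant* dichotomy for every finite domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complexity of Holant\*(F) for every finite domain and every finite set F of algebraic complex-valued signatures, with no restriction on symmetry or arity. If tree gadgets over F degenerate to the pair of tensors that counts perfect matchings in cubic bipartite graphs, the problem is #P-hard, even on planar graphs. Otherwise a single algorithm solves it in deterministic polynomial time. The criterion is decidable, and it is decidable in polynomial time for each fixed domain size.

## 1. Introduction

Let $q\ge2$ and let $V=\overline{\mathbb Q}^{\,q}$, with the bilinear dot product. A *signature* of arity $n$ is a function $[q]^n\to\overline{\mathbb Q}$, that is, a tensor in $V^{\otimes n}$. An instance of $\mathrm{Holant}(F)$ is a multigraph with a signature $f_v\in F$ and an ordering of the incident edges at each vertex $v$. The task is to compute
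$$\sum_{\sigma:\,\text{edges}\to[q]}\ \prod_v f_v(\sigma|_v).$$
In $\mathrm{Holant}^*(F)$ all unary signatures may also be used. They are given in the input, over an arbitrary fixed number field. A *gadget* is an instance with dangling edges, and it defines a signature on those edges.

### Previous results

- **Domain size 2.** Cai, Lu and Xia classified Holant\* for symmetric signatures [7] and then for arbitrary ones [8]. Backens and Goldberg showed that the hard sets are universal [1]. Liu, Meng and Wang recently classified Boolean Holant without free unaries [15].
- **Domain size 3.** Holant\* was classified for one symmetric ternary signature by Cai, Lu and Xia [9]. Cai and Ihm treated sets of symmetric signatures, first real [5] and then complex [6].
- **Domain size 4.** Holant\* was classified for one symmetric ternary signature, with values in $\{0,1\}$ by Liu, Fan and Cai [16] and with real values by Li [14].
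- **Arbitrary domains.** Dichotomies are known when all equality signatures are free [2], and for one ternary signature invariant under all permutations of the domain [4].

We know of no earlier Holant\* dichotomy for $q\ge5$, or for asymmetric signatures with $q\ge3$.

### New results

Put
$$W(a,b)=a\otimes a\otimes b+a\otimes b\otimes a+b\otimes a\otimes a .$$
Let $\mathcal T(F)\subseteq V^{\otimes3}$ be the Zariski closure of the set of scalar multiples of signatures of ternary *tree* gadgets built from $F$ and unaries.

**Definition.** $F$ is *wild* if $\mathcal T(F)$ contains $W(a,b)$ and $W(a',b')$ for some vectors with
$$a\cdot a'=b\cdot b'=1,\qquad a\cdot b'=b\cdot a'=0. \tag{1}$$
Otherwise $F$ is *tame*.

Placing these two tensors on the two sides of a cubic bipartite graph counts its perfect matchings. This turns out to be the only source of hardness.

**Theorem A (dichotomy).** Let $F$ be any finite set of signatures on any finite domain.

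1. If $F$ is tame, then $\mathrm{Holant}^*(F)$ is computable in deterministic polynomial time.
2. If $F$ is wild, there is a finite set $\mathcal U$ of unary signatures such that $\mathrm{Holant}(F\cup\mathcal U)$ is #P-hard under polynomial-time Turing reductions, even on planar instances.

Let $d_F(n)$ be the dimension of the Zariski closure of the set of all $n$-ary gadget signatures over $F$ and unaries. Let $\Delta\ge3$ bound the arities in $F$.

**Theorem B (expressive power).** If $F$ is tame, then $d_F(n)\le 2^qq^\Delta n$ for all $n\ge1$. If $F$ is wild, then $d_F(n)\ge\binom n2$ for all $n\ge3$.

**Theorem C (recognition).** Tameness is decidable, given $q$ and $F$. For fixed $q$ and a fixed list of arities, it is defined by finitely many polynomial equations. For fixed $q$ it is decidable in polynomial time, with $F$ given by tables over an explicitly presented number field.

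Cai and Ihm asked whether tractability can be recognized in polynomial time when $q=3$ [6, §4.5.3]. Theorem C gives such a test for every $q$. We do not list normal forms for tame sets, and we make no claim about Holant without free unaries.

### Method and credit

We simplify the instance instead of classifying the signatures. Section 3 gives reduction rules based on invariant subspaces and on tensor factorization in the universal cover. Section 4 attaches an algebraic group to any instance that admits no reduction. The structure of this group shows that the instance has value zero, is a disguised union of cycles, or is wild. Section 5 deduces the theorems.

Lemma 4(a) generalizes the vanishing arguments of [3, 6]; see also [18]. Rule R4 generalizes the edge factoring of [6]. Li [14] used the algebraic group generated by the slices of a ternary signature, together with finite generation and interpolation. Lemma 9 follows his interpolation, which he adapts from Liu and Meng. Lemma 1 is an algebraic form of a theorem of Popescu and Rohrlich [17]. Standard facts on algebraic groups are in [11, 12].

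## 2. Tensors and networks

In Sections 2–4, $k$ is an algebraically closed field of any characteristic. We need this generality because the algorithm works modulo primes. *Generic* means on a nonempty Zariski open set of parameters, and *limit* refers to Zariski closure.

### Tensors

A tensor has finitely many *legs*, each carrying a finite-dimensional space. To *cap* a leg is to contract it with a vector of the dual space. The *support* at a leg, or at a set of legs, is the smallest subspace in which the tensor lies there. The tensor is *concise* at a leg if its support there is the whole space.

Capping all legs but two leaves a matrix, the *transfer* between those legs. Its rank for generic caps is their *generic rank*.

A nonzero tensor is *prime* if it is not a tensor product over a partition of its legs into two nonempty sets. The irreducible factors of a multilinear polynomial are multilinear in disjoint sets of legs. So every nonzero tensor has a prime factorization, unique up to scalars, and it can be taken over any field containing the entries.

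**Lemma 1.** Let $X,Y$ be disjoint sets of legs of $\psi\neq0$. Suppose that every capping of the other legs gives a product of a tensor on $X$ and a tensor on $Y$. Then no prime factor of $\psi$ meets both $X$ and $Y$. In particular, any two legs of a prime tensor have generic rank at least 2.

*Proof.* Choose $x_0,y_0$ such that $\psi(x_0,y_0,u)$ is a nonzero polynomial in the remaining variables $u$. Then
$$\psi(x,y,u)\,\psi(x_0,y_0,u)=\psi(x,y_0,u)\,\psi(x_0,y,u).$$
Each irreducible factor of $\psi$ divides one of the two nonzero factors on the right. ∎

### Networks

A *network* $\Gamma$ has finitely many vertices $v$, each with a tensor $T_v$. The space of a leg $h$ is $V_h$. Some legs are paired into edges $\{h,\bar h\}$, with $V_{\bar h}=V_h^*$. Loops and parallel edges are allowed. Paired legs are *darts* and the others are *external*. The *degree* of a vertex counts its darts. The *value* $Z(\Gamma)$ is the tensor on the external legs obtained by contracting all edges. We call $\Gamma$ *concise* if every $T_v$ is nonzero and concise at every dart.

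A *walk* is a sequence of darts in which $h_{i+1}$ lies at the vertex of $\bar h_i$ and differs from $\bar h_i$.

**Lemma 2.** In a connected network of minimum degree at least 3, there is a walk from any dart to any other.

*Proof.* The uniform random walk on darts is doubly stochastic, so its weak components are strongly connected. At a vertex of degree at least 3, all its darts and their reverses lie in one weak component. Hence there is only one component. ∎

A *$\Gamma$-tree* is a network whose graph is a finite tree, whose vertices are copies of vertices of $\Gamma$, and whose edges join a copy of some $h$ to a copy of $\bar h$. These are the finite subtrees of the universal cover of $\Gamma$. The external legs of a tree are its *ends*. The *type* of an end is the leg of $\Gamma$ that it copies.

Cap all but two or three ends of a $\Gamma$-tree. If every vertex lies on a path between open ends, we call the result a *path* or a *tripod*, respectively. Any fully capped branch can be replaced by a single cap, so this condition loses no tensors.

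For each list of types of the open ends, let $\mathcal C$ be the closure of the scalar multiples of these tensors. Let $\mathcal C_{\mathcal U}$ be the same set with caps restricted to $\mathcal U$. Contraction is polynomial, so both families are closed under attaching a binary member to another member. The family $\mathcal C$ is also closed under capping one leg of a ternary member.

Call $\Gamma$ *wild* if there are a dart $h$ and nondegenerately paired planes $E\subseteq V_h$ and $E'\subseteq V_{\bar h}$ such that
$$W(x,y)\in\mathcal C\quad\text{for all }x,y\in E,\text{ and for all }x,y\in E'. \tag{2}$$
Call it *finitely wild* if (2) holds with $\mathcal C_{\mathcal U}$ for a finite $\mathcal U$. The same definitions apply to a signature set, where any two legs may be joined. The next lemma shows that this agrees with the definition in Section 1.

**Lemma 3.** Let $a,b$ and $a',b'$ be dual bases of $E$ and $E'$. If $W(a,b),W(a',b')\in\mathcal C$, then $E\otimes E'\subseteq\mathcal C$ and (2) holds.

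*Proof.* Capping gives the matrices $\left(\begin{smallmatrix}t&1\\1&0\end{smallmatrix}\right)$ in $E\otimes E$ and $\left(\begin{smallmatrix}s&1\\1&0\end{smallmatrix}\right)$ in $E'\otimes E'$, for all $s,t$. Their products include all elementary unipotent matrices, which generate $\mathrm{SL}(E)$. Scaling and closure give $\mathrm{End}(E)=E\otimes E'$. Apply these maps and their transposes to the two given tensors. ∎

### Induced factorizations

Let $\Gamma$ be concise, let $B$ be a $\Gamma$-tree, and let $h$ be a copy of a dart at a vertex $v$ of $B$. The part of $B$ beyond $h$ defines a linear map $\varphi_h$ from $V_h$ to the tensor product of the spaces at the ends beyond $h$. If $h$ is itself an end, $\varphi_h$ is the identity.

By induction from the leaves, every $\varphi_h$ is injective. Since
$$Z(B)=\Big(\bigotimes_{h\text{ at }v}\varphi_h\Big)T_v ,$$
we have $Z(B)\ne0$, and its support beyond $h$ is $\varphi_h(V_h)$.

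If $Z(B)=\bigotimes_\alpha\psi_\alpha$, this support is the tensor product of the supports of the $\psi_\alpha$. We obtain *induced factorizations*
$$V_h=\bigotimes_\alpha V_{h,\alpha},\qquad T_v=\bigotimes_\alpha T_{v,\alpha}.$$
They are dual across each edge of $B$, because $Z(B)=(\varphi_h\otimes\varphi_{\bar h})(\mathrm{id})$. Attaching further trees at the ends of $B$ preserves any factorization of $Z(B)$. So enlarging $B$ can only refine the factorizations induced by its prime factors.

## 3. Reduction rules

We always apply the first applicable rule.

**R1 (cleaning).** If some vertex tensor is zero, the value is zero. Otherwise pass to connected components, or delete an edge of dimension 1, or contract a non-loop edge with an endpoint of degree at most 2.

If R1 does not apply, there are two possibilities. The network may be *trivial*, that is, one vertex with at most one loop. Otherwise it is *clean*: it is connected, has minimum degree at least 3, and has all edge dimensions at least 2. The remaining rules apply only to clean networks.

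### Ideals

An *ideal* is a family of subspaces $U_h\subseteq V_h$, indexed by darts, with the following property. For distinct darts $h,h'$ at a vertex $v$, capping $T_v$ at $h$ with a vector of $U_{\bar h}$ leaves support inside $U_{h'}$ at $h'$.

Put $U_h^\dagger=(U_{\bar h})^\perp$. The property says that $T_v$ vanishes whenever one dart is capped from $U$ and another from $U^\dagger$. Thus $U^\dagger$ is an ideal, and so is $U\cap U^\dagger$.

Let $\Gamma[U]$ be the network on the same graph with spaces $U_h/(U_h\cap U_h^\dagger)$. Its tensors are obtained by restricting the multilinear forms $T_v$ to caps from $U$ and passing to the quotients. External legs are unchanged.

**Lemma 4.** Let $\Gamma$ be clean, and let $K$ and $U$ be ideals.

- (a) If $K\subseteq K^\dagger$, then $Z(\Gamma)=Z(\Gamma[K^\dagger])$.
- (b) If $U\cap U^\dagger=0$, then $Z(\Gamma)=Z(\Gamma[U])+Z(\Gamma[U^\dagger])$.
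- (c) If $\Gamma$ is concise and $U$ is nonzero at one dart, then it is nonzero at every dart. The same holds with "proper" in place of "nonzero".

*Proof.* (a) Choose decompositions $V_h=K_h\oplus N_h\oplus L_h$ with $K_h\oplus N_h=K_h^\dagger$, dual across each edge. An edge then pairs $K$ with $L$ and $N$ with $N$.

Expand $Z(\Gamma)$ by labelling each dart $K$, $N$ or $L$. In a nonzero term, the edges force equally many labels $K$ and $L$. If a vertex has a dart labelled $L$, the ideal property forces all its other darts to be labelled $K$, and there are at least two of them. So there are at least twice as many labels $K$ as labels $L$. Hence every label is $N$, and this term is $Z(\Gamma[K^\dagger])$.

(b) The hypothesis gives $\dim U_h\le\dim U_{\bar h}$ for every dart, so equality holds. Thus $V_h=U_h\oplus U_h^\dagger$, dually across edges. No vertex tensor mixes the two summands, and $\Gamma$ is connected.

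(c) By conciseness, a nonzero cap on one dart never kills $T_v$. So being nonzero propagates along walks, and Lemma 2 applies. For properness, apply this to $U^\dagger$. ∎

**R2 (supports).** Suppose $T_v$ is not concise at a dart $h$. Let $K_{\bar h}$ be the annihilator of its support, and let $K$ be zero elsewhere. This is an ideal with $K\subseteq K^\dagger$. Replace $\Gamma$ by $\Gamma[K^\dagger]$.

**R3 (ideals).** Suppose $\Gamma$ is concise and has a nonzero proper ideal $U$. If $K=U\cap U^\dagger$ is nonzero, apply Lemma 4(a). Otherwise apply Lemma 4(b).

By Lemma 4(c), R3 lowers the dimension of *every* edge. It is the only rule that creates a sum.

### Layers

Let $\Gamma$ be clean and concise. Fix a vertex $v$ and take larger and larger trees $B$ around a copy of $v$. The prime factors of $Z(B)$ induce finer and finer factorizations of $T_v$. After absorbing scalar factors, these stabilize. Call the final factors the *layers* at $v$.

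A tree containing large balls around both endpoints of an edge shows that the final factorizations are dual across that edge. So the layers are the vertices of a concise network $\Gamma'$, whose darts are the factors $V_{h,\alpha}$ of dimension greater than 1. We have $Z(\Gamma')=Z(\Gamma)$. Each layer has at most one dart over any given dart of $\Gamma$.

**Lemma 5.** If some $\Gamma$-tree has a non-prime value, then some vertex has at least two layers. Moreover, there is an $\ell_0$ such that no walk of $\ell_0$ darts in $\Gamma$ has two different lifts to $\Gamma'$.

*Proof.* Every prime factor of a tree occurs at some vertex, and every edge carries some factor. If only one factor occurs at each vertex, connectedness shows that there is only one factor.

For the second assertion, choose at each vertex a ball that induces its layers, and let $\ell_0$ exceed all their radii by 2. Two different lifts of a walk start in different layers, and hence in different prime factors of the ball. They stay in those factors along the walk, because layers refine the factorizations induced by the ball. Both lifts then reach the same end of the ball. But an end belongs to only one prime factor. ∎

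**R4 (layers).** If some $\Gamma$-tree has a non-prime value, replace $\Gamma$ by $\Gamma'$.

The rules terminate. Apart from passing to components, each step either lowers $\sum_{\text{darts}}(\dim V_h)^2$ or splits vertices while keeping the same legs. No rule increases the maximum degree or the maximum edge dimension.

A clean network to which no rule applies is *terminal*. Thus a terminal network is concise, has no nonzero proper ideal, and has only prime trees.

### Wildness passes back through the rules

**Lemma 6.** Suppose a rule applied to $\Gamma$ produces $\Gamma'$, possibly as one of several components or summands. If $\Gamma'$ is wild, so is $\Gamma$. If $\Gamma'$ is finitely wild, so is $\Gamma$.

*Proof.* For R1, every capped $\Gamma'$-tree is a capped $\Gamma$-tree, and a finite set of caps stays finite.

For the other rules, let $h,E,E'$ witness that $\Gamma'$ is wild, and write $V'_h$ for its spaces. By Lemma 3, the projection $\pi\in E\otimes E'$ onto $E$ is a limit of paths. Since $\pi=\pi^\ell$, it is a limit of paths with at least $\ell$ vertices, for every $\ell$. So there are arbitrarily long paths
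$$c:V'_h\to V'_h,\qquad c':V'_{\bar h}\to V'_{\bar h}$$
for which $\langle cx,c'y\rangle$ is nondegenerate on $E\times E'$. Fix such a pair.

We construct linear maps $\iota,\iota'$ from $V'_h,V'_{\bar h}$ to the spaces of a dart of $\Gamma$ and its reverse, with two properties.

1. $\langle\iota x,\iota'y\rangle$ is a nonzero constant times $\langle cx,c'y\rangle$.
2. For each $\Gamma'$-tripod $g$ with open ends of type $h$, the tensor $\iota^{\otimes3}g$ is a multiple of a $\Gamma$-tripod. The same holds for $\iota'$ and $\bar h$. A finite set of caps for $\Gamma'$ requires only a finite set for $\Gamma$.

Then $\iota E$ and $\iota'E'$ witness the conclusion.

*The case $\Gamma'=\Gamma[U]$.* Lift each cap on a dart to a vector of $U$, and denote the resulting $\Gamma$-gadgets by tildes. If the open ends of a lifted gadget are also capped from $U$, every vector passed along the tree lies in $U$. So the lifted gadget then has the same value as the original.

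Every vertex of $\tilde c$ has a capped dart, since degrees are at least 3. Hence $\tilde c$ has support in $U$ at both open ends. It therefore induces a map $\iota[x]=\tilde cx$ for $x\in U_h$, with transpose $y\mapsto[\tilde c^{\mathsf T}y]$. Define $\iota'$ in the same way. The previous paragraph gives property 1 and the identity $\iota^{\otimes3}g=\tilde c^{\otimes3}\tilde g$.

*The case of layers.* A $\Gamma'$-tree determines a $\Gamma$-tree of the same shape. Split into layers, the latter consists of the given $\Gamma'$-tree and some other $\Gamma'$-trees. These other trees have nonzero values, and by Lemma 5 their diameters are less than $\ell_0$.

Take $c,c'$ with more than $\ell_0+1$ vertices, and join their output ends. Each of the other trees through the joining edge stays away from the two input ends. Cap these trees by basis vectors so that their values are nonzero. Cutting the joining edge again gives vectors $z,z'$ in the remaining tensor factors of that edge, with $\langle z,z'\rangle\ne0$. Put
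$$\iota x=cx\otimes z,\qquad \iota'y=c'y\otimes z'.$$

Given $g$, take the $\Gamma$-tree underlying $c^{\otimes3}g$ and use product caps. Cap the other trees that meet its open ends as just chosen. Cap all remaining other trees by basis vectors that give nonzero scalars. The result is a nonzero multiple of $\iota^{\otimes3}g$. The same works for $\iota'$. ∎

## 4. Terminal networks

Call a network a *ribbon network* if it has the following form.

- The space of each dart is a tensor product of two spaces of dimension at least 2, dually across each edge.
- Each $T_v$ is a product of tensors, each involving two of these factors, from different darts, and possibly some external legs.

An example of such a vertex tensor is $\mathrm{tr}(xyz)$ on square matrices. The value of a ribbon network is the value of a disjoint union of cycles.

**Proposition 7.** A terminal network $\Gamma$ satisfies at least one of the following.

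- (a) $Z(\Gamma)=0$.
- (b) $\Gamma$ is a ribbon network.
- (c) $\Gamma$ is wild, and is finitely wild if $\operatorname{char}k=0$.

The proof occupies this section.

### 4.1 Probes

Let $r$ be the least generic rank between two ends of dart type in any $\Gamma$-tree. By Lemma 1, $r\ge2$. Fix a dart $o$. Extending the two ends along walks cannot increase their generic rank. So by Lemma 2 there is a tree $\Lambda$, with marked ends of types $\bar o$ and $o$, whose transfer $M(u)\in\mathrm{End}(V_o)$ has generic rank $r$. Here $u$ denotes the caps.

By minimality, $M(u)M(u')$ has generic rank $r$. It therefore generically has the kernel of $M(u')$ and the image of $M(u)$. Replacing $\Lambda$ by two copies in series, we may assume that $M(u)^2$ also has generic rank $r$.

Fix a generic $u_0$. Let $e$ be the idempotent with the same image and kernel as $M(u_0)$, and put $S=\operatorname{im}e$. Identify $S^*$ with $\operatorname{im}e^{\mathsf T}$. A nonempty closed subsemigroup of an algebraic group is a subgroup, so $e$ is a limit of powers of $M(u_0)$. For generic $u$,
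$$\ker eM(u)=\ker M(u),\qquad \operatorname{im}M(u)e=\operatorname{im}M(u). \tag{3}$$

A *probed tree* is built as follows.

1. Take a $\Gamma$-tree and choose at least two ends of type $o$ or $\bar o$.
2. Extend each chosen end by an uncapped copy of $\Lambda$, its *sleeve*. The outer marked end of a sleeve is a *port*. All other ends are *free*.
3. Apply $eM(u_j)$ at each port of type $o$ (an *output*). Apply $(M(u_j)e)^{\mathsf T}$ at each port of type $\bar o$ (an *input*). The $u_j$ are independent generic parameters.

The resulting tensor $\psi$ has space $S$ at outputs and $S^*$ at inputs. It has two properties.

**(P1)** *The tensor $\psi$ is prime, and any two ports have generic rank $r$.*

By (3), step 3 differs from attaching further generically capped copies of $\Lambda$ only by injective maps at the ports. So any two legs have the same generic rank as in some $\Gamma$-tree. This is at least 2 for all pairs and at least $r$ for ports.

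**(P2)** *If all ports are outputs, the maps $\varphi_h$ for darts outside the sleeves remain injective after step 3.*

It suffices to check one sleeve. Suppose $eM(u_j)M(u)y=0$ for all $u$. Then $M(u)y=0$ for generic $u$, and hence for all $u$. Conciseness gives $y=0$.

By (P2), factorizations of $\psi$ induce factorizations outside the sleeves exactly as in Section 2.

### 4.2 The transfer group

Let $G$ consist of the elements of $\mathcal C$ in $e\,\mathrm{End}(V_o)\,e=\mathrm{End}(S)$ that are invertible on $S$. It is a closed submonoid of $\mathrm{GL}(S)$, so it is an algebraic group. It contains the scalars. Let $G^\circ$ be its identity component.

*The group $G$ is irreducible.* A nonzero proper subspace of $V_o$ invariant under all transfers along closed walks would generate a nonzero proper ideal. So, by Burnside's theorem, these transfers and the identity span $\mathrm{End}(V_o)$.

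Let $X$ be the identity or the transfer along a fixed closed walk. By (3) and the minimality of $r$, the operator $eM(u)XM(u')e$ lies in $G$ for generic parameters. Hence it lies in the span of $G$ for all parameters. By linearity the same holds for every $X\in\mathrm{End}(V_o)$. So $G$ spans $\mathrm{End}(S)$.

*Transfers between outputs respect $G^\circ$.* By Lemma 2 and (P1), some probed tree has an invertible transfer $\beta:S\to S^*$ between two inputs. Let $c:S^*\to S$ be any invertible transfer between two outputs. For $g\in G$,
$$cg^{\mathsf T}c^{-1}=(cg^{\mathsf T}\beta)(c\beta)^{-1}\in G .$$
By connectedness and dimension,
$$c\,(G^\circ)^{\mathsf T}c^{-1}=G^\circ. \tag{4}$$

*A unital product on $S$.* Take a probed tree with two inputs and one output, and cap its free ends generically. This gives a bilinear map $\mu:S\times S\to S$. By (P1), $P=\mu(\cdot,y_0)$ and $Q=\mu(x_0,\cdot)$ are invertible for suitable $x_0,y_0$. Following Kaplansky's trick, put
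$$x\circ y=\mu(P^{-1}x,Q^{-1}y).$$
This product has unit $1=\mu(x_0,y_0)$.

Its left multiplications form an $r$-dimensional linear space inside $\mathcal C$ that contains the identity. The invertible members form an irreducible set, so they lie in $G^\circ$. The same holds for right multiplications. In particular,
$$\text{some nonscalar }X\text{ has }I+tX\in G^\circ\text{ for all but finitely many }t. \tag{5}$$

By Clifford's theorem, $S=S_1\oplus\dots\oplus S_s$ with simple $G^\circ$-modules $S_i$. Each $S_i$ is stable under left and right multiplication, so $S_i\circ S_j=0$ for $i\ne j$. Write $1=\sum_i1_i$ with $1_i\in S_i$. Multiplication by $1_i$ is the projection onto $S_i$, and it lies in the span of $G^\circ$. Hence the $S_i$ are pairwise non-isomorphic, and they are the only simple submodules.

If $s=1$, then $G^\circ$ is irreducible, so it is reductive with scalar centre. Let $H_1,\dots,H_m$ be its almost simple factors. Then $m\ge1$ and
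$$S=A_1\otimes\dots\otimes A_m,$$
where $H_i$ acts irreducibly on $A_i$ and $\dim A_i\ge2$. There are now three cases.

### 4.3 If $s\ge2$, the value is zero

For a subtree $B$ of the universal cover, finite or not, let $C(B)$ be its *centroid*. This consists of the families $X_h\in\mathrm{End}(V_h)$, indexed by the darts at its vertices, such that

- $X_{\bar h}=X_h^{\mathsf T}$ on every edge of $B$, and
- $X_hT_v=X_{h'}T_v$ for all darts $h,h'$ at the same vertex $v$.

By conciseness, a family is determined by any one member. For three distinct darts at $v$,
$$X_hY_hT_v=X_hY_{h'}T_v=X_{h''}Y_{h'}T_v=X_{h''}Y_hT_v=Y_hX_hT_v .$$
It follows that $C(B)$ is a commutative algebra, embedded in any one $\mathrm{End}(V_h)$.

Suppose $B$ is finite. Extend each of its ends of dart type to an output port. By (4), an invertible transfer between two ports maps each $S_i^*$ onto some $S_{\sigma(i)}$. The space of caps is irreducible, so for each pair of ports one permutation $\sigma$ serves for all caps.

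After relabelling the summands at each port, we therefore have $\psi=\psi_1+\dots+\psi_s$, where $\psi_i\neq0$ has support in $S_i$ at every port. Every dart of $B$ has ports on both sides. So the support of $\psi$ beyond it is the direct sum of the supports of the $\psi_i$. By (P2), this decomposes every $V_h$ into $s$ nonzero summands, dually across edges, and every $T_v$ is block diagonal. Thus $C(B)$ contains an idempotent other than 0 and 1.

As $B$ grows, the algebras $C(B)$ decrease and stabilize at the centroid of the whole cover. This algebra therefore has at least two primitive idempotents. Deck transformations permute them. So each dart of $\Gamma$ receives a well-defined set of at least two nonzero orthogonal idempotents with sum 1.

Insert this sum on every edge and expand $Z(\Gamma)$. A term can be nonzero only if, at each vertex, the selected idempotents belong to the same primitive idempotent of the centroid. Their images would then form a nonzero proper ideal of $\Gamma$. There is no such ideal, so $Z(\Gamma)=0$.

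### 4.4 If $s=1$ and $m\ge2$, the network is a ribbon network

Here all ports are outputs. Split each port into $m$ legs with spaces $A_1,\dots,A_m$, called *pins*. The prime factors of $\psi$ after this splitting are its *blocks*.

Fix ports $a\ne b$. By (4), an invertible transfer between them conjugates each algebra $\mathrm{End}(A_i^*)$ to some $\mathrm{End}(A_{\sigma(i)})$. It is therefore a tensor product of $m$ isomorphisms. By irreducibility of the space of caps, one permutation $\sigma$ gives a product form for all caps.

By Lemma 1, $\psi$ is a product of $m$ tensors, which we call the *$(a,b)$-parts*. Each contains one pin of $a$ and one pin of $b$, and contains every other port entirely or not at all. Every block lies in one part.

**Claim 1.** *Every block has exactly two pins, and they belong to different ports.*

The parts show that a block has at most one pin of each port. A block with no pins contradicts the primeness in (P1). A block with one pin contradicts the invertibility in (P1).

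Suppose a block has pins of three ports $a,b,c$. Let $x$ be another pin of $a$. The $(a,b)$-part containing $x$ avoids that block, so it avoids the whole port $c$. Similarly, the $(a,c)$-part containing $x$ avoids $b$.

The intersection of these two parts is a union of blocks. It contains $x$ and no other pin of $a$, $b$ or $c$. It contains each remaining port entirely or not at all. So $x$ splits off as a tensor factor of every transfer between $a$ and $b$. This contradicts (P1) and proves the claim.

Say that a block *crosses* an edge if it has legs on both sides of it.

**Claim 2.** *We have $m=2$. If an edge outside the sleeves has ports on both sides, exactly two blocks cross it, and each has a pin on each side.*

Choose ports $a,b$ on opposite sides. Each $(a,b)$-part contains a block with a pin on each side, since otherwise its transfer would have rank at most 1. So there are at least $m$ such blocks.

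Cut the edge. On each side, one block contains the new free end; call these blocks $Q_1$ and $Q_2$. All other blocks on either side are blocks of $\psi$ that do not cross the edge. Hence the pins of every crossing block are among those of $Q_1$ and $Q_2$.

If side 1 has at least two ports, then $Q_1$ has two pins by Claim 1. Taking any such example gives $m=2$. It follows that each $Q_i$ has at most two pins in every case. The two blocks already found use all four pins, so no other block crosses. This proves the claim.

For each vertex $v$, choose a probed tree $\tau_v$ consisting of $v$ and, at each dart, a path of at least four vertices followed by a sleeve. By the claims, its blocks induce a factorization of $T_v$ of the form required in a ribbon network. It remains to check that these factorizations are dual across edges.

Lift an edge to the universal cover, and place $\tau_v$ and $\tau_{v'}$ at its endpoints. Beyond any other dart at these endpoints lie at most two of their paths. Since all degrees are at least 3, a walk starting there can leave both trees within two further steps, before reaching a sleeve.

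So there is a path through the edge that leaves both trees on each side without entering their sleeves. Complete it to a probed tree $\rho$ with two ports and fresh generic parameters. Then $\tau_v\cup\rho$ is a probed tree, obtained from either $\tau_v$ or $\rho$ by attaching branches at free ends. Its induced factorization of the edge refines those from $\tau_v$ and from $\rho$. By Claim 2, all three have exactly two nontrivial factors, so they coincide. The same holds for $\tau_{v'}\cup\rho$. Thus $\Gamma$ is a ribbon network.

### 4.5 If $s=m=1$, the network is wild

Put $H=H_1$. Let $\lambda=\sum_in_i\omega_i$ be the highest weight of $S$ for the simply connected cover of $H$, where the $\omega_i$ are the fundamental weights. Let $w$ be a highest weight vector.

*The weight $\lambda$ is fundamental.* The orbit map from the flag variety of $H$ to $\mathbb P(S)$ pulls $\mathcal O(1)$ back to $\bigotimes_iL_i^{n_i}$. Here $L_i$ is the pullback of an ample line bundle on $H/P_i$, and $P_i$ is the maximal parabolic subgroup belonging to $\omega_i$.

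Take $X$ from (5) and a generic flag $\xi$. The curve $t\mapsto(I+tX)\xi$ extends to a morphism from $\mathbb P^1$. The composite map to $\mathbb P(S)$ has the form $t\mapsto[y+tXy]$, so it has degree at most 1.

The kernel of the action of $G^\circ$ on $H/P_i$ is a normal subgroup not containing $H$, so it consists of scalars. Since $X$ is nonscalar, the curve has nonconstant image in every $H/P_i$. Each $L_i$ therefore has degree at least 1 on it. Hence $\sum_in_i\le1$. Since $\dim S\ge2$, we get $\lambda=\omega_j$ for some $j$.

*A plane carrying all binary maps.* Let $\alpha_j$ be the corresponding simple root, and let $J\subseteq H$ be the associated image of $\mathrm{SL}_2$. The only weights of the form $\lambda-n\alpha_j$ are $\lambda$ and $\lambda-\alpha_j$. Their weight spaces span a plane $E$, on which $J$ acts as $\mathrm{SL}(E)$. Let $\pi$ be the projection onto $E$ along the other weight spaces.

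Choose a cocharacter $\nu$ that is zero on $\alpha_j$ and positive on the other simple roots. Then
$$\pi=\lim_{t\to\infty}t^{-\langle\lambda,\nu\rangle}\nu(t).$$
So $\mathrm{End}(E)\pi$ lies in the closure of $k^*H$, and hence in $\mathcal C$. Put $E'=\operatorname{im}\pi^{\mathsf T}$.

*A ternary tensor on that plane.* Take a probed tree with three inputs and cap its free ends generically. This gives a trilinear form $T$ on $S$ that is concise at each leg. We claim that its restriction to $g_1E\times g_2E\times g_3E$ is concise for generic $g_1,g_2,g_3\in H$.

The groups $P_j$ and $J$ generate $H$. So a rational map on $H$ that is right invariant under both is constant. Also, $P_j$ fixes the line through $w$, we have $Jw\subseteq E$, and $Hw$ spans $S$.

Suppose the restriction is never concise at the first leg. Fix $g_2,g_3$, and consider the induced map $\phi:S\to(g_2E\otimes g_3E)^*$. It has rank at most 1 on every $gE$. If $\phi\ne0$, the rational map $g\mapsto[\phi(gw)]$ is therefore right invariant under $P_j$ and $J$. It is constant, so $\operatorname{rank}\phi\le1$.

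This holds for all $g_2,g_3$. Consequently
$$(g_2,g_3)\longmapsto[T(\cdot,g_2w,g_3w)]\in\mathbb P(S^*)$$
is right invariant under $P_j$ and $J$ in each variable, and so is constant. Then $T$ has one-dimensional support at its first leg, contradicting $r\ge2$. The same argument applies to the other legs. Intersecting three nonempty open sets proves the claim.

Thus $\mathcal C$ contains a concise tensor in $E'^{\otimes3}$. The dual argument, with three outputs and the opposite parabolic subgroup, gives one in $E^{\otimes3}$.

A concise $2\times2\times2$ tensor is a two-dimensional space of $2\times2$ matrices containing an invertible matrix. In suitable bases this space is spanned by $I$ and a nonscalar $Y$. If $Y$ has a repeated eigenvalue, the tensor is equivalent to $W$. Otherwise it is equivalent to the tensor with $Y=\left(\begin{smallmatrix}0&1\\0&t\end{smallmatrix}\right)$ for every $t\ne0$, so it has $W$ as a limit. All linear maps on $E$ and $E'$ are available, so (2) holds.

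*Finitely many caps suffice in characteristic zero.* The construction used $H$, the scalars, $e$, and two fixed tripods. So it suffices to show $H\subseteq\mathcal C_{\mathcal U}$ for a finite $\mathcal U$.

The invertible scalar multiples of operators $ege$, with $g$ a path, form a dense subset $\Sigma$ of $G$. Choose a finite subset of $\Sigma$ that generates a closed subgroup of the largest possible dimension. Let $N$ be the identity component of that subgroup. Then $N\subseteq\mathcal C_{\mathcal U}$ for a finite $\mathcal U$.

Every larger finite subset gives the same $N$. Hence $N$ is normal in $G$, and $\Sigma$ generates a dense locally finite subgroup of $G/N$. By the Jordan–Schur theorem [10, §36], a locally finite linear group in characteristic zero has an abelian subgroup of finite index. So $G^\circ/N$ is abelian, and $H=[H,H]\subseteq N$.

This completes the proof of Proposition 7. ∎

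## 5. Proofs of the theorems

### 5.1 Expressive power

Work over $\overline{\mathbb Q}$. Call a network *small* if its spaces have dimension at most $q$ and each vertex has at most $\Delta$ legs. Let $\mathcal L_0$ be the set of values of small networks with at most one cycle in each component. Let $\mathcal L_{j+1}$ consist of the tensor products, over any partition of the legs, of sums of two members of $\mathcal L_j$.

**Lemma 8.** For $n\ge1$, the $n$-ary signatures in $\mathcal L_j$ form a finite union of images of explicit polynomial maps, each with at most $2^jq^\Delta n$ parameters. If $F$ is not finitely wild, every gadget signature over $F$ and unaries lies in $\mathcal L_q$.

*Proof.* Components without external legs are scalars and can be absorbed. In a component with at most one cycle and $n'\geq1$ external legs, merge vertices with at most two legs into their neighbours. Either one vertex remains, or all vertices have at least three legs. Since $\sum_v(\#\text{legs at }v-2)\le n'$, at most $n'$ vertices remain. This proves the first assertion for $j=0$. Each further level at most doubles the number of parameters per leg.

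For the second assertion, apply the rules to a gadget. Throughout, each vertex tensor is the value of a small tree network. Indeed, the rules only join two vertices along an edge, cap legs, and apply linear maps to individual legs. A layer, or a factor of a ribbon vertex, is obtained in this way by capping the other factors.

Therefore the trivial networks and ribbon networks that arise have values in $\mathcal L_0$. By Lemma 6 and Proposition 7, every other terminal network that arises has value zero. Only R3 creates sums, and it lowers all edge dimensions in its component. So sums are nested to depth at most $q$. ∎

Now suppose $F$ is wild, with dual bases $a,b$ and $a',b'$. Read $a$ as 0 and $b$ as 1. Then $W(a,b)$ is the Boolean signature $\mathrm{ExactOne}_3$. By Lemma 3, any Boolean binary function is available on an edge, as a limit of gadgets in $E'\otimes E'$. A tree of copies of $\mathrm{ExactOne}_3$ joined by disequalities gives $\mathrm{ExactOne}_n$.

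Put $\mathrm{ExactOne}_n$ at each vertex of the complete graph $K_n$, with one dangling edge per vertex. Put $\operatorname{diag}(1,x_{ij})$ on the edge $ij$. The resulting tensor is a limit of gadget signatures. Its entry with zeros exactly at positions $i,j$ is $x_{ij}$. Hence $d_F(n)\ge\binom n2$.

Together with Lemma 8, this proves Theorem B. The quadratic bound eventually exceeds the linear one, so it also shows that
$$\text{every wild }F\text{ is finitely wild.} \tag{6}$$

### 5.2 Hardness

The *centre* of a tripod over $F$ is the signature at which its three arms meet, together with the ordered triple of legs that they use. There are finitely many centres.

**Lemma 9.** Fix $F$, a finite set $\mathcal U$ of caps, and a centre. Given $N$, one can find in time $N^{O(1)}$ tripods $g_1,\dots,g_D$ with this centre and caps in $\mathcal U$ such that the $g_i^{\otimes N}$ span the powers $g^{\otimes N}$ of all such tripods. This span contains $t^{\otimes N}$ for every limit $t$ of scalar multiples of such tripods.

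*Proof.* The powers lie in the space of symmetric $N$-tensors over $V^{\otimes3}$, which has dimension $N^{O(1)}$. Start with the capped centres. Repeatedly extend one arm of a retained tripod by one capped vertex, and retain the result if its power enlarges the span.

Each extension acts linearly on powers. So when the process stops, the span contains all the powers. There are polynomially many retained tripods, each of polynomial size, and their entries have polynomial bit length.

A linear functional vanishing on the span is a homogeneous polynomial vanishing on the tripods. It therefore vanishes at $t$. ∎

*Proof of Theorem A(2).* Counting all matchings in planar graphs is #P-hard [13]. Given a planar graph, discard its isolated vertices. At a vertex of degree $d$, place $\mathrm{ExactOne}_{d+2}$, with one spare leg capped by $a'$ and the other by $a'+b'$. Build these signatures from trees as above, and put binary equalities on the original edges. This planar network counts the matchings.

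Equality and disequality both have the form $x\otimes y+y\otimes x$ for a basis $x,y$ of $E'$. Each is therefore a capping of some $W(x,y)$. So the network uses only finitely many unaries and three fixed symmetric tensors $t_1,t_2,t_3$ from (2).

By (6), each $t_i$ is a limit of scalar multiples of tripods with caps in one finite set $\mathcal U$. We may take these tripods to have a fixed centre. If $t_i$ occurs $N_i$ times, use Lemma 9 to write $t_i^{\otimes N_i}$ as a linear combination of powers of tripods. This expresses the number of matchings as a computable linear combination of polynomially many instances over $F$ and a fixed finite set of unaries.

Tripods with the same centre have plane embeddings with their open ends in the same cyclic order. Since each $t_i$ is symmetric, we can order its incident edges to match. So all the instances are planar. ∎

### 5.3 The algorithm

Repeated changes of basis might produce very large numbers. We avoid this by running the rules over finite fields.

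**Lemma 10.** Let $k_0$ be a finite field, and let $F$ be a signature set over $k_0$ that is tame over $\overline{k_0}$. An instance of $\mathrm{Holant}^*(F)$ over $k_0$ of size $n$ can be evaluated in deterministic time $(n|k_0|)^{O(1)}$, with constants depending only on $q$ and $\Delta$.

*Proof.* There are no external legs, and degrees and dimensions stay bounded. So vectors, subspaces and tensor factorizations at a single vertex can be enumerated, even over extensions of bounded degree. Rules R1 and R2 are linear algebra. We implement the remaining steps over the current finite field.

*Rule R3.* Ideals are the submodules of $\bigoplus_hV_h$ for the algebra generated by the coordinate projections and the transfers through single vertices. We can test for a nonzero proper ideal by generating one from each vector of each $V_h$.

If the module is simple over the current field, its endomorphism ring is a finite extension field. This field acts on each $V_h$, so its degree is at most $q$. If the degree is 1, the module is absolutely simple. Otherwise it becomes reducible over that extension. So it suffices to search extensions of degree at most $q$. We enlarge the field only when R3 is applied.

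*Rule R4.* A *splitting* of a dart is an ordered factorization $V_h=X\otimes Y$. A splitting of a vertex is a choice of splittings of its darts under which $T_v$ is a product of a tensor on the first factors and a tensor on the second.

Mark every dart splitting that has a one-dimensional factor. Then repeatedly mark a splitting of $h$ if its dual on $\bar h$ extends to a vertex splitting whose other darts are marked. This takes polynomial time.

By induction, a splitting is marked exactly when it continues beyond $h$ through a finite tree whose ends are not split. So the vertex splittings with all darts marked are exactly those induced by factorizations of trees. These are the ways to divide the layers at that vertex into two sets, and they are all defined over the current field. Their minimal nontrivial parts are the layers. By Lemma 5, this also decides whether R4 applies.

*Terminal networks.* By Lemma 6, no network that arises is wild. By Proposition 7, it suffices to recognize and evaluate ribbon networks, and otherwise return 0.

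For distinct darts $h,h'$ at $v$, compute by linear algebra
$$D(h,h')=\{X\in\mathrm{End}(V_h): X_hT_v=Y_{h'}T_v\text{ for some }Y\in\mathrm{End}(V_{h'})\},$$
where subscripts indicate the leg on which an operator acts.

In a terminal ribbon network, each $T_v$ is a product of nondegenerate pairings. The two factors of $V_h$ are paired with different darts, because $T_v$ is prime. An operator on either factor can be moved across its pairing, and operators that can be moved to different darts commute. Hence $D(h,h')$ is the full matrix algebra of the factor paired with $h'$, or the scalars if there is no such factor.

These algebras are defined over the current finite field, and they split over it by Wedderburn's theorem. So they determine the only possible ribbon structure. We check this structure. If it is valid, the value is a product of traces around cycles.

*Running time.* Each application of R3 produces at most two networks and lowers all their edge dimensions. Its nesting depth is at most $q$, so the total degree of field extension is at most $q^q$. The termination measure in Section 3 bounds the number of other steps at each level by a polynomial. ∎

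*Proof of Theorem A(1).* After scaling, the entries of $F$ and of the input unaries lie in $\mathbb Z[\theta]$ for a fixed algebraic integer $\theta$. Choose polynomials $\Phi_1,\dots,\Phi_\ell$ over $\mathbb Z[\theta]$ that define $\mathcal T(F)$.

Since $F$ is tame, the equations (1) together with
$$\Phi_i(W(a,b))=\Phi_i(W(a',b'))=0\qquad(1\le i\le\ell)$$
have no solution. By the Nullstellensatz, the ideal they generate over $\mathbb Z[\theta]$ contains a nonzero integer $N_0$.

For each shape of tripod, the vanishing of $\Phi_i$ is a polynomial identity in the caps. It survives every homomorphism $\mathbb Z[\theta]\to\overline{\mathbb F}_p$. Hence for $p\nmid N_0$, every such reduction of $F$ is tame over $\overline{\mathbb F}_p$.

The value of an instance lies in $\mathbb Z[\theta]$, and its coordinates in the power basis have polynomial bit length. Take a prime $p$ dividing neither $N_0$ nor the discriminant of the minimal polynomial of $\theta$. Apply Lemma 10 at every root of that polynomial in $\overline{\mathbb F}_p$. A Vandermonde system then gives the coordinates modulo $p$. Primes of polynomial magnitude suffice to recover them by Chinese remaindering. ∎

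### 5.4 Recognition

*Proof of Theorem C.* The tensor $g^{\otimes N}$ has degree at most $N$ in each coordinate of each cap. So caps from $\{0,\dots,N\}^q$ give the same span as arbitrary caps. The procedure of Lemma 9 therefore computes the homogeneous polynomials of degree $N$ that vanish on $\mathcal T(F)$.

*Decidability.* Run two searches in parallel.

- Compute these polynomials for increasing degrees. At each stage, test by elimination whether they exclude all pairs $W(a,b),W(a',b')$ satisfying (1). By the Hilbert basis theorem, this search stops exactly when $F$ is tame.
- Enumerate gadgets, and test by elimination whether their signatures lie outside $\mathcal L_q$. By Section 5.1, this search stops exactly when $F$ is wild.

*Polynomial equations.* By Section 5.1, $F$ is tame exactly when every gadget signature lies in the Zariski closure of $\mathcal L_q$. For each shape of gadget and each choice of unaries, this is a closed condition on the entries of $F$. The intersection of these conditions is defined by finitely many equations.

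*Polynomial time.* Fix $q$. Let $\mathcal Z$ be the set of pairs $(t,t')$ of ternary signatures for which $\{t,t'\}$ is tame. It is closed, Galois invariant, and invariant under scaling either member. So it is defined by a fixed finite list of bihomogeneous polynomials over $\mathbb Q$.

We claim that $F$ is tame if and only if every pair of tripods over $F$ lies in $\mathcal Z$. If $F$ is tame, this holds because a tree of tripods is a tree gadget over $F$. Conversely, if all pairs of tripods lie in $\mathcal Z$, then $\mathcal T(F)\times\mathcal T(F)\subseteq\mathcal Z$. This excludes the wild pairs $W(a,b),W(a',b')$.

A polynomial of bidegree $(N,N')$ is bilinear in $t^{\otimes N}$ and $t'^{\otimes N'}$. So it suffices to test it on the spanning tripods of Lemma 9.

The degrees are constants, so the spans have constant dimension and the retained tripods have a bounded number of signatures from $F$. The set of caps also has constant size. A signature of arity $n$ thus has $2^{O(n)}$ relevant cappings, which is polynomial in the size $q^n$ of its table. For a symmetric signature in the usual compact encoding, only the multiset of caps matters, and the count is again polynomial. The whole test runs in polynomial time. ∎
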